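\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\NBr}{N_{\mathrm{Br}}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Density of cubic surfaces failing the Hasse principle}
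\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are about $A^{20}$ cubic surfaces over $\QQ$ of height at most $A$. We show that the number with a Brauer--Manin obstruction to the Hasse principle is $\gg A^8$ and $\ll A^{28/3+\ve}$. The best previous upper bound was $O(A^{19})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A variety over $\QQ$ fails the Hasse principle if it has points over every completion of $\QQ$, but no rational point. Smooth cubic surfaces are the simplest Fano hypersurfaces for which this happens. The first example, found by Swinnerton-Dyer \cite{SD62}, is
\begin{equation}\label{eq:SD}
t(t+x)(2t+x)=\Nm_{K/\QQ}(x+\theta y+\theta^2z),
\end{equation}
where $K=\QQ(\theta)$ and $\theta^3-7\theta^2+14\theta-7=0$. It is explained by the Brauer--Manin obstruction, and Colliot-Th\'el\`ene and Sansuc \cite{CTS} conjecture that so is every other example. Elsenhans and Jahnel \cite{EJ2} have shown that such examples are Zariski dense in moduli. Our aim is to count them.

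This kind of question was studied by de la Bret\`eche and Browning \cite{BB}, who obtained an asymptotic formula for the number of counter-examples in a four-parameter family of Ch\^atelet surfaces. Every surface in their family carries the same quaternion algebra, and the counter-examples have logarithmic density. The family of all cubic surfaces behaves differently. Its generic member has no non-constant Brauer class, and so one must first find out how many members have one.

The height of a cubic surface $X\subset\PP^3$ over $\QQ$ is the largest modulus of a coefficient of a primitive integral form defining it. Among the smooth surfaces of height at most $A$, of which there are $\asymp A^{20}$, we let
\begin{itemize}
\item[---] $\NBr(A)$ be the number with $X(\mathbf{A}_\QQ)\neq\emptyset$ and $X(\mathbf{A}_\QQ)^{\Br}=\emptyset$,
\item[---] $N_3(A)$ be the number for which $\Br(X)/\Br(\QQ)$ has an element of order $3$.
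\end{itemize}

Poonen and Voloch \cite{PV} conjectured that almost all Fano hypersurfaces satisfy the Hasse principle. This was proved by Browning, Le Boudec and Sawin \cite{BLS}, apart from the case of cubic surfaces, which has recently been settled by Browning and Zanoli \cite{BZ}. The latter authors also prove that $\NBr(A)\ll A^{19}$. They expect this to be far from the truth, pointing to a conjecture of O'Dorney which would give the exponent $16+\ve$ (see \cite[\S 6]{BZ}). Our main result goes well beyond this.

\begin{theorem}\label{t:main}
For any $\ve>0$ and all large $A$, we have
$$
A^8\ll \NBr(A)\leq N_3(A)\ll A^{28/3+\ve}.
$$
\end{theorem}

In particular $\gg A^8$ cubic surfaces of height at most $A$ fail the Hasse principle. Theorem~\ref{t:main} is unconditional, but its upper bound applies to all failures of the Hasse principle only if one admits the conjecture of Colliot-Th\'el\`ene and Sansuc.

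We expect that $8$ is the correct exponent. We have not been able to prove this, although we can say where any further surfaces would have to lie. The equation of a surface counted by $N_3(A)$ has a Galois-stable Cayley--Salmon decomposition $F=P+P'$, in which $P$ and $P'$ are products of linear forms over $\overline\QQ$. These products can have much larger height than $F$. In \S\ref{s:global} we define a number $M(X)\geq1$ which measures the discrepancy.

\begin{theorem}\label{t:M}
For any $\ve>0$ and $Z\geq 1$, the number of surfaces counted by $N_3(A)$ for which $M(X)\leq Z$ is
$$
\ll A^{8+\ve}+A^{20/3+\ve}Z.
$$
Moreover, every surface counted by $N_3(A)$ has $M(X)\ll A^{8/3}$.
\end{theorem}

Thus the exponent $8+\ve$ holds for the surfaces with $M(X)\leq A^{4/3}$. The upper bound in Theorem~\ref{t:main} follows on taking $Z\asymp A^{8/3}$.

The proof has three steps. In \S\ref{s:global} we bound $M(X)$ by means of one of Coble's irrational invariants. This has degree $4$ in $F$, whereas the discriminant has degree $32$. The six planes of the decomposition define a sextic algebra, and $F$ corresponds to four short vectors in a lattice in this algebra. In \S\ref{s:local} we show that the lattice can be taken to be an invertible module over one of rather few orders. In \S\S\ref{s:prep}--\ref{s:upper} we estimate the fourth moment of the number of short vectors as the module varies. This uses Hecke's unfolding of a torus integral, a device which Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} have used to control torus orbits in the cusp. The lower bound is proved in \S\ref{s:lower} by deforming \eqref{eq:SD}, in the spirit of Mordell \cite{Mordell} and of \cite{EJ2}.

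\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
Constants implied by $\ll$ depend at most on $\ve$, whose value may change from line to line. For each place $v$ of $\QQ$ we fix an embedding $\overline\QQ\subset\overline\QQ_v$, and we write $|G|_v$ for the largest absolute value of a coefficient of a polynomial $G$. We fix a finite set of places $S$, containing $\infty$ and the primes up to $30$, which will be enlarged in \S\ref{s:global}. When working at the place $v$, we write $x\lesssim y$ if $x\leq c_vy$, where $c_v$ depends only on $v$ and \emph{$c_v=1$ for $v\notin S$}. We write $x\approx y$ if $x\lesssim y\lesssim x$.

If $q\leq A^{O(1)}$ is a positive integer, then $O(1)^{\omega(q)}\ll A^\ve$, and there are $O(A^\ve)$ integers up to $A^{O(1)}$ composed of primes dividing $q$. We use these facts, and the divisor bound, without comment.

A compact subset of a $\QQ_v$-vector space will be called \emph{convex} if it is a $\ZZ_p$-module when $v=p$, and if it is convex and symmetric when $v=\infty$. It is a \emph{body} if it also spans. Given at most six linear forms $\phi_i$ over $\overline\QQ_v$ and a convex set $U$, there exists $u\in U$ such that
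\begin{equation}\label{eq:generic}
|\phi_i(u)|_v\approx\sup_U|\phi_i|_v\quad\text{for all $i$}.
\end{equation}
For $p\notin S$ this holds because an $\FF_p$-vector space is not a union of six proper subspaces.

Let $Y=\prod_vY_v$ be an adelic body in a $\QQ$-vector space of bounded dimension, and let $\vol$ be Tamagawa measure. The finite components of $Y$ define a lattice, and $Y_\infty$ defines a norm on it. The number of rational points in $Y$ is $\gg\vol(Y)$, and it is $\asymp\vol(Y)$ if these points span. The product of the successive minima is $\asymp1/\vol(Y)$. For a rational subspace $U$, the dual body $Y^\vee$ satisfies
\begin{equation}\label{eq:dual}
\vol(Y^\vee\cap U^\perp)\asymp\frac1{\vol(Y\bmod U)}\asymp\frac{\vol(Y\cap U)}{\vol(Y)}.
\end{equation}

\subsection{The Brauer group}
We refer to \cite[Ch.~9]{Dolgachev} for the geometry of a smooth cubic surface $X$. The root system $E_6$ in the geometric Picard group contains $40$ subsystems of type $3A_2$. Each divides the $27$ lines into three sets of nine. The subgroup of $W(E_6)$ preserving each of the three sets is $W(3A_2)=S_3^3$.

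\begin{lemma}\label{l:brauer}
We have $\NBr(A)\leq N_3(A)$. If $X$ is counted by $N_3(A)$, then the Galois group acts on its lines through one of the groups $W(3A_2)$, and its image in each factor $S_3$ is transitive.
\end{lemma}

\begin{proof}
Swinnerton-Dyer \cite{SD93} shows that $\Br(X)/\Br(\QQ)$ is killed either by $2$ or by $3$, and that if it has an element of order $3$ then the three sets of nine lines belonging to some subsystem $3A_2$ are each Galois stable (see also \cite{EJ1}). If the image in a factor $S_3$ were intransitive, a root would be stable up to sign. Then $X$ would blow down to a Severi--Brauer surface over a quadratic extension, which rules out elements of order $3$.

Suppose that the group is killed by $2$ and that $(x_v)$ is an adelic point. Let $y_v$ be the residual point on a general tangent line at $x_v$. Then $2x_v+y_v$ is rationally equivalent to the section of $X$ by a fixed line over $\QQ$, whence $(y_v)$ is orthogonal to $\Br(X)$.
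\end{proof}

Until \S\ref{s:lower} we assume that $X$ is counted by $N_3(A)$, with primitive equation $F$, and we fix a subsystem as in the lemma. The three factors $S_3$ define cubic fields $K_1,K_2,K_3$. Let $\delta_i$ be the square-free part of the discriminant of $K_i$.

Let $\{i,j,k\}=\{1,2,3\}$. The $i$th factor $S_3$ fixes each line in the $i$th set of nine. These lines form a $3\times3$ array, whose rows and columns are permuted by the other two factors. They lie in six tritangent planes, one for each permutation $\pi\in S_3$, the plane containing the three lines in the graph of $\pi$. The even permutations give one \emph{trihedron}, and the odd ones give another. We have a unique decomposition
$$
F=P_i+P_i',
$$
where $P_i$ and $P_i'$ are equations for the two trihedra. We put $G_i=P_i-P_i'$. A reflection interchanges the two trihedra precisely when it belongs to the $j$th or $k$th factor, and so the coefficients of $G_i$ lie in $\sqrt{\delta_j\delta_k}\,\QQ$.

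\subsection{The sextic algebra}
Take $i=3$, and let $\fA$ be the \'etale algebra of the six planes. It depends only on $K_1$ and $K_2$. An element $u\in\fA$ has six coordinates $u_\pi$. Let $E\subset\fA$ be the quadratic algebra of the two trihedra, with conjugation $\xi\mapsto\xi'$, and write $\Nm=\Nm_{\fA/E}$. By Hilbert's Theorem 90 there exist a linear map $\ell:\QQ^4\to\fA$ and $\nu\in E^*$ such that
\begin{equation}\label{eq:F}
F(x)=\Tr_{E/\QQ}\bigl(\nu\Nm\ell(x)\bigr).
\end{equation}
The map $\ell$ is injective, since $X$ is not a cone. Let $W\subset\fA$ be the plane orthogonal to $\ell(\QQ^4)$ under the trace form. It is the space of linear relations between the six planes.

\begin{lemma}\label{l:W}
No coordinate vanishes identically on $W$. If $\alpha\in W$ is non-zero and not invertible, then $E=\QQ\times\QQ$. In this case $\fA=\fA'\times\fA''$, where $\alpha$ is a unit of $\fA'$ and the coordinates of $\fA''$ all belong to one trihedron.
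\end{lemma}

\begin{proof}
If a coordinate vanished on $W$, the other five planes would have a common point, which would be singular on $X$. Next, some Galois element acts as a $3$-cycle in each of the first two factors, and it permutes one trihedron cyclically. Hence $\fA$ is a field if $E$ is one, and otherwise $\fA$ has a cubic field factor corresponding to a trihedron. Finally $\dim\fA'\geq3$, because the planes are distinct.
\end{proof}

Let $d$ and $D$ be the absolute values of the discriminants of $\fA$ and $E$, and let $\ff$ be the relative discriminant, so that $d=D^3\Nm_{E/\QQ}\ff$. The primes outside $S$ which divide $d$ divide the discriminant of $F$, whence $d\leq A^{O(1)}$. For $p\notin S$ put $e=v_p(\delta_1\delta_2)$. The ramified possibilities are as follows, up to interchanging $K_1$ and $K_2$.
$$
\begin{array}{l|ccccc}
\text{order of inertia on $K_1,K_2$}&(2,1)&(2,2)&(3,1)&(3,2)&(3,3)\\ \hline
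e&1&2&0&1&0\\
v_p(d)&3&2&4&5&2
\end{array}
$$
In the last case inertia acts trivially on exactly one trihedron. Thus $p$ splits in $E$, and the $p$-part of $\ff$ is the square of one of the two primes above $p$.

Let $h(\delta)$ be the number of $3$-torsion ideal classes in $\QQ(\sqrt\delta)$. By class field theory, there are $\ll A^\ve H$ pairs $(K_1,K_2)$ with given $\delta_1,\delta_2,d$, where $H=h(\delta_1)h(\delta_2)$. By Davenport and Heilbronn \cite{DH} we have
\begin{equation}\label{eq:DH}
\sum_{|\delta|\leq x}h(\delta)\ll x.
\end{equation}

\section{Global constraints}\label{s:global}

Consider the normalisation of the affine space of quaternary cubic forms in the $W(E_6)$-cover which marks the lines. The prime divisors above the discriminant are indexed by the roots up to sign, and the inertia group of each is generated by the corresponding reflection. We shall use the following classical fact (see Coble \cite{Coble}, and \cite{CGL} for a modern account). To each subsystem $3A_2$ is attached a regular function $\gamma$ on this normalisation, satisfying
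\begin{equation}\label{eq:weight}
\gamma(cF\circ g)=c^4(\det g)^3\gamma(F),
\end{equation}
whose divisor is the sum of the nine prime divisors indexed by the roots of the subsystem. We may take $\gamma$ to be defined over $\QQ$. Each of the nine reflections changes its sign. For our form $F$, therefore, $\gamma=\gamma(F)$ is a non-zero element of $\sqrt{\delta_1\delta_2\delta_3}\,\QQ$.

\begin{lemma}\label{l:coble}
If $S$ is large enough, then every marked non-singular form $F$ over $\overline\QQ_v$ satisfies
$$
|\gamma|_v\lesssim|F|_v^4,\qquad|\gamma G_i|_v\lesssim|F|_v^5,\qquad|\gamma|_v^2\,|G_1|_v|G_2|_v|G_3|_v\lesssim|F|_v^{11}.
$$
\end{lemma}

\begin{proof}
It is enough to show that the coefficients of $\gamma G_i$ and $\gamma^2G_1\otimes G_2\otimes G_3$ have no poles in codimension one. They are then homogeneous and integral over the polynomial ring in the coefficients of $F$, as is $\gamma$, and this gives the bounds.

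Let $F$ approach a general nodal form, with vanishing root $r$. Two tritangent planes have the same limit only if the reflection in $r$ interchanges them. If the two trihedra have different limits, then $P_i$ and $P_i'$ remain bounded. Hence $G_i$ can have a pole only when $r$ lies in the $j$th or $k$th factor $A_2$. There are $20$ pairs of trihedra interchanged by a given reflection, and they are exhibited by the identity
$$
L_1x_2x_3+x_1L_2x_3+x_1x_2L_3+s^2L_1L_2L_3=\frac{\prod_{n=1}^3(x_n+sL_n)-\prod_{n=1}^3(x_n-sL_n)}{2s},
$$
in which the $L_n$ are general linear forms in $x_1,\dots,x_4$. Indeed, at $s=0$ the left hand side is a general nodal form, together with a choice of three of the six lines through the node. The discriminant vanishes to order one in $s^2$, so that $s$ is a local parameter on the cover. The pole of $G_i$ is therefore simple. Thus along each of the nine divisors where $\gamma$ vanishes two of the $G_i$ have a simple pole, and there are no other poles.
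\end{proof}

We now define
$$
m_{i,v}=\max\left\{1,\frac{|G_i|_v}{|F|_v}\right\},\qquad
M_{i,v}=\begin{cases}m_{i,v},&\text{if $v\in S$},\\ \max\{m_{i,v},|\delta_j\delta_k|_v^{-1/2}\},&\text{if $v\notin S$}.\end{cases}
$$

\begin{lemma}\label{l:three}
We have $|\gamma|_v^2M_{1,v}M_{2,v}M_{3,v}\lesssim|F|_v^8$.
\end{lemma}

\begin{proof}
This follows from Lemma~\ref{l:coble} if $M_{i,v}=m_{i,v}$ for all $i$. So let $v=p\notin S$ and $|F|=1$, dropping the subscript. The form $\gamma G_i$ is $p$-integral with coefficients in $\sqrt{\delta_i}\,\QQ$, whence
\begin{equation}\label{eq:parity}
|\gamma G_i|\leq|\delta_i|^{1/2}.
\end{equation}
We claim that $|\gamma|^2\leq|\delta_1\delta_2\delta_3|$. Let $s=v_p(\delta_1\delta_2\delta_3)$. Since $v_p(\gamma^2)\equiv s\pmod2$, only $s=2$ and $s=3$ need attention.

If $s=2$, choose $i$ with $p\mid\delta_i$. Then $|G_i|\neq1$. If $|G_i|>1$ then $|\gamma|<1$. If $|G_i|<1$ then the reduction of $F$ is a product of linear forms, and so can be written without $x_4$. The substitution $x_4\mapsto x_4/c$, with $|c|<1$ close to $1$, keeps $F$ integral, and \eqref{eq:weight} again gives $|\gamma|<1$. This suffices.

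If $s=3$, we need to show that $|\gamma|^2<p^{-1}$. By \eqref{eq:parity} we may assume that $|G_3|\leq1$, so that $P_3$ and $P_3'$ are integral. Inertia acts on each trihedron as a transposition. Over the maximal unramified extension each of $P_3,P_3'$ therefore has the shape $L(L_1^2-pL_2^2)$, with integral linear forms $L,L_1,L_2$. In suitable coordinates it follows that $F\in(x_1,x_2)^2$ modulo $p$. On multiplying $x_1$ and $x_2$ by $\sqrt p$ we make $F$ divisible by $p$, and \eqref{eq:weight} gives $|\gamma|\leq p^{-1}$. This proves the claim.

The claim and \eqref{eq:parity} show that $|\gamma|M_{i,p}\leq|\delta_i|^{1/2}$ for each $i$. If $M_{k,p}=|\delta_i\delta_j|^{-1/2}$ for some $k$, the lemma follows on multiplying these inequalities for $i$ and $j$.
\end{proof}

We number the three factors so that $\prod_vM_{i,v}$ is least when $i=3$, and we put
$$
M=M(X)=\prod_vM_{3,v},\qquad m_v=m_{3,v},\qquad m=\prod_vm_v\leq M.
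$$
Let $B=\prod_vB_v$ be the standard adelic unit ball for $\QQ^4$.

\begin{lemma}\label{l:rho}
Let $B'\supseteq B$ be an adelic body such that $|F(x)|_v\lesssim|F|_v$ for all $v$ and all $x\in B'_v$. Then
$$
\vol(B')\ll\rho_0,\qquad\text{where }\rho_0=A^{4/3}M^{-1/2}.
$$
In particular $M\ll A^{8/3}$.
\end{lemma}

\begin{proof}
Write $B_v'=g_vB_v$ with $g_v\in\mathrm{GL}_4(\QQ)$, up to a bounded factor at infinity. We have $|F\circ g_v|_v\approx|F|_v$ and $|G_i\circ g_v|_v\gtrsim|G_i|_v$. Applying Lemma~\ref{l:three} to $F\circ g_v$, we obtain
$$
|\gamma|_v^2\,|\det g_v|_v^6\,M_{1,v}M_{2,v}M_{3,v}\lesssim|F|_v^8.
$$
The product formula now gives $\vol(B')^6M^3\ll A^8$. For the last assertion take $B'=B$.
\end{proof}

\section{Local constraints}\label{s:local}

In this section we work in $\fA_v=\fA\otimes\QQ_v$, with the measure that is self-dual for the trace form. The maximal order $\cO_p$ has volume $|d|_p^{1/2}$. We put
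$$
\|u\|=\max_\pi|u_\pi|_v,\qquad T(u)=\sum_\pi\sgn(\pi)u_\pi.
$$
Let $0<\eta\leq1$. In the application $\eta=1/m_v$. Accordingly, when $v=p\notin S$ we assume that $\eta=p^{-k/2}$, with $k=0$ or $k\equiv e\pmod2$. We call $p$ \emph{special} if $k=e=2$.

A convex set $U\subset\fA_v$ is \emph{admissible} if $\|u\|\lesssim1$ and $|T(u^j)|_v\lesssim\eta$ for all $u\in U$ and $j\leq3$. By Newton's identities, the second condition says that the characteristic polynomials of $u$ on the two trihedra differ by $\lesssim\eta$, and it then holds for all $j\leq30$. An \emph{$\eta$-ring} is an admissible body $R$ which contains $1$ and the ball $\|u\|\leq\eta$, and for which $R\cdot R$ lies in a bounded dilate of $R$. For $p\notin S$ we require $R$ to be an order.

\begin{lemma}\label{l:vol}
Any $\eta$-ring has $\vol(R)\lesssim\eta^3$. If $\fA''$ is a factor of $\fA$ of dimension $n$, whose coordinates all belong to one trihedron, then $\vol(R\cap\fA''_v)\lesssim\eta^{(n+1)/2}$.
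\end{lemma}

\begin{proof}
The square of the volume is the absolute value of the Gram determinant of $T(uw)$ on a basis of $R$, and this matrix has entries $\lesssim\eta$. On $\fA''_v$ we have $T=\pm\Tr$. Thus the trace is $\lesssim\eta$ on $R\cap\fA_v''$, and the same argument bounds the volume of the trace zero section by $\eta^{(n-1)/2}$.
\end{proof}

\begin{lemma}\label{l:cover}
Put $g_v=\eta^{-1/3}$ if $v\in S$, and $g_p=p^{\lfloor k/6\rfloor}$ if $p\notin S$. There is a family of $\eta$-rings such that every admissible set lies in one of them. The family has $\ll g_v(\log(2/\eta))^5$ members if $v\in S$, and $\ll g_p(k+1)^5$ members if $p\notin S$.

If $k=0$ it consists of $\cO_p$. If $p$ is special it consists of one order $R$, of volume $p^{-3}$, in which the non-units have density $O(1/p)$, and for which $R^\vee=(p\sqrt{\delta_1\delta_2})^{-1}R$.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. If $p$ is special, then $E_p$ is unramified, and the coordinates of $u\in\cO_p$ on the two trihedra reduce to $(x,y,y)$ and $(x',y',y')$, for some $x,y\in\cO_E/p$. Admissibility says that $x,y\in\FF_p$. This defines an order $R$ of index $p^2$ in $\cO_p$, and so of volume $p^{-3}=\eta^3$. It is therefore self-dual for $T(uw)/p$, and the assertions follow.

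For the general case let $\fA^0$ be the kernel of $\Tr_{\fA/E}$. The projection of an admissible set to $E_v$ lies in the set $\{\xi:\|\xi\|\lesssim1,\ |\xi-\xi'|_v\lesssim\eta\}$, and its projection to $\fA_v^0$ is admissible. Conversely, the sum of this subset of $E_v$, an admissible subset of $\fA_v^0$ and the ball of radius $\eta$ is an admissible body $R_0$. By polarisation we have $|T(u_1\cdots u_j)|_v\lesssim\eta$ for $u_1,\dots,u_j\in R_0$ and $j\leq30$. By the Cayley--Hamilton theorem, applied to a basis of $R_0$, the convex hull of these products is an $\eta$-ring. Hence it suffices to cover the admissible sets $U\subset\fA_v^0$ by the stated number of admissible sets.

Let $K_i^0$ be the trace zero plane in $K_i\otimes\QQ_v$, with the supremum norm on its three coordinates. The formula $(x\otimes y)_\pi=\sum_nx_ny_{\pi(n)}$ identifies $K_1^0\otimes K_2^0$ with $\fA_v^0$. Under this identification $\|\cdot\|$ is $\approx$ the tensor product norm, since ramification outside $S$ is tame. The form $T(u^2)$ is a constant multiple of $\det u$, and $T((x\otimes y)^3)$ is a constant multiple of $\Delta(x)\Delta(y)$, where $\Delta(x)=\prod_{n<n'}(x_n-x_{n'})$. Both facts follow from the behaviour under $S_3\times S_3$, and both constants are units outside $S$.

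Let $\lambda=\max_U\|u\|$. If $\lambda^2\leq\eta$, we use the ball of radius $\eta^{1/2}$. Otherwise take $u\in U$ of norm $\lambda$. By the singular value decomposition, there are bases $x,x'$ of $K_1^0$ and $y,y'$ of $K_2^0$, orthogonal up to $\approx$, such that $u=x\otimes y+c\,x'\otimes y'$ and $\|x\|\|y\|\approx\lambda$. Write
$$
w=w_{11}\,x\otimes y+w_{12}\,x\otimes y'+w_{21}\,x'\otimes y+w_{22}\,x'\otimes y'
$$
for $w\in U$. The bounds for $T(u^2)$ and $T(uw)$ show that the last term has norm $\lesssim\eta/\lambda$. Put
$$
r_1=\sup_U|w_{21}|_v\frac{\|x'\|}{\|x\|},\qquad r_2=\sup_U|w_{12}|_v\frac{\|y'\|}{\|y\|}.
$$
Then $r_1,r_2\lesssim1$. The bound for $T(w^2)$, together with \eqref{eq:generic}, gives $r_1r_2\lesssim\eta/\lambda^2$. Next put
$$
s_1=\max\Bigl\{r_1,\min_{n\neq n'}\frac{|x_n-x_{n'}|_v}{\|x\|}\Bigr\},
$$
and define $s_2$ similarly. The tensor $(w_{11}x+w_{21}x')\otimes(w_{11}y+w_{12}y')$ differs from $w_{11}w$ by $\lesssim\eta/\lambda$. Hence the bound for $T(w^3)$ yields
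$$
|\Delta(w_{11}x+w_{21}x')\Delta(w_{11}y+w_{12}y')|_v\lesssim\eta.
$$
Applying \eqref{eq:generic} to the six linear factors, we deduce that $s_1s_2\lesssim\eta/\lambda^3$.

The same calculation shows that, whenever
\begin{equation}\label{eq:box}
r_1,r_2\lesssim 1,\qquad r_1r_2\approx\eta/\lambda^2,\qquad s_1s_2\lesssim\eta/\lambda^3,
\end{equation}
the box in which the four terms of $w$ have norms $\lesssim\lambda,\lambda r_2,\lambda r_1,\lambda r_1r_2$ is admissible. (For the cubic condition it is enough to treat $|w_{11}|_v\approx1$.) Given $\lambda,r_1,r_2$, this box depends, up to $\approx$, only on the discs of radii $r_1$ and $r_2$ about $[x]\in\PP(K_1^0)$ and $[y]\in\PP(K_2^0)$. These points lie within distance $s_1$ and $s_2$ of a zero of $\Delta$.

Suppose that $v\in S$. We increase $(r_1,r_2)$, first towards $(s_1,s_2)$ and then towards $(1,1)$, until $r_1r_2\approx\eta/\lambda^2$. With $s_i$ recomputed from the new $r_i$, the conditions \eqref{eq:box} hold and the box contains $U$. For given dyadic sizes of $\lambda,r_i,s_i$, all of which are $\gg\eta$, the number of boxes is
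\begin{equation}\label{eq:discs}
\ll\frac{s_1s_2}{r_1r_2}\ll\min\{\lambda^2/\eta,\,1/\lambda\}\leq\eta^{-1/3}.
\end{equation}

When $v=p\notin S$ we must avoid losing a factor $p$ in counting discs. Put $\Gamma_1=p^\ZZ\|x'\|/\|x\|$ and $\Gamma_2=p^\ZZ\|y'\|/\|y\|$. Initially $r_i\in\Gamma_i\cup\{0\}$. Moreover $\eta/\lambda^2\in\Gamma_1\Gamma_2$, because $T$ takes values in $\sqrt{\delta_1\delta_2}\,\QQ_p$ and $k\equiv e\pmod2$. Let $s_i^-$ be the largest element of $\Gamma_i\cup\{0\}$ not exceeding $s_i$. We increase $r_i$ inside $\Gamma_i$ to $s_i^-$, one step at a time, then to $s_i$, and then to $1$, stopping when $r_1r_2=\eta/\lambda^2$. All the parameters can be kept in $p^{\ZZ/6}$. For $r\in\Gamma_i$ with $r\leq s_i$, the rational points with given $\Gamma_i$ in a disc of radius $s_i$ lie in $O(s_i^-/r)$ discs of radius $r$. If we stop in the first stage, the number of boxes is therefore $O(s_1^-s_2^-/(r_1r_2))$. This ratio is an integral power of $p$, and it is at most $\eta^{-1/3}$ as in \eqref{eq:discs}. If we stop later, the number is $O(1)$. In both cases it is $O(g_p)$.
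\end{proof}

After dilating the rings at places in $S$, we may also assume the following. Each $R$ in the family contains a set $\cV$ of volume $\gg\vol(R)$, whose elements have all coordinates $\approx1$, such that the admissible sets assigned to $R$ lie in $uR$ for every $u\in\cV$. For $p\notin S$ we take $\cV=R^*$, and for $v\in S$ we take $\cV=1+cR$ with $c$ small.

\section{Counting: preliminaries}\label{s:prep}

We may assume that $A/2<|F|_\infty\leq A$. By \eqref{eq:generic} there are points $x_v\in B_v$ with $|\ell_\pi(x_v)|_v\approx|\ell_\pi|_v$ for all $\pi$. Let $t^F$ be the idele $(\ell(x_v))_v$ of $\fA$, and put $a_v=|P_3|_v$ and $a_v'=|P_3'|_v$. Then $\nu\Nm t^F$ belongs to $\cD=\prod_v\cD_v$, where
$$
\cD_v=\{\xi\in E_v:|\xi|_v\approx a_v,\ |\xi'|_v\approx a_v',\ |\xi+\xi'|_v\lesssim|F|_v\}.
$$
The convex set $\ell(B_v)/t_v^F$ contains $1$, and by \eqref{eq:F} its elements satisfy $\|u\|\lesssim1$ and $|\Nm u-(\Nm u)'|_v\lesssim1/m_v$. Replacing $u$ by $u+c$ for scalars $c$, we see that this set is admissible for $\eta=1/m_v$. Let $R_v$ be the ring assigned to it by Lemma~\ref{l:cover}, and put $R=\prod_vR_v$ and $\omega=\vol(R)$.

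Any idele $t$ with $\nu\Nm t\in\cD$ has norm $|t|\asymp a$, where
\begin{equation}\label{eq:a}
a=\prod_va_va_v'\asymp\frac{A^2m^2}{n},\qquad n=\prod_v\max\Bigl\{\frac{a_v}{a_v'},\frac{a_v'}{a_v}\Bigr\}.
\end{equation}
On each field factor of $\fA$ the norm of $t^F$ is comparable to a height, and so is $\gg1$. In particular $n\leq A^{O(1)}$. If $D=1$, the norm of $t^F$ on any factor belonging to one trihedron is $\ll Am$.

Let $\Sigma$ consist of $S$ and the primes with $m_p>1$. We write $\ff=\ff_0\fc^2$, where $\fc$ collects the primes outside $\Sigma$ with inertia of type $(3,3)$, and we put $d_0=D^3\Nm_{E/\QQ}\ff_0$. The \emph{profile} of $F$ consists of
$$
\delta_1,\quad\delta_2,\quad\ff_0,\quad(m_v,a_v,a_v')_v,
$$
together with the dyadic size of $\omega$ and the dyadic size $C$ of the norm of $\fc$. For $v\in S$ we only record $m_v,a_v,a_v'$ up to a factor $2$. The \emph{model} of $F$ is the triple $(K_1,K_2,R)$. For a given profile let $b$ be the product of the special primes, and put
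$$
g=\prod_vg_v,\qquad\kappa=\prod_{p\notin S}\kappa_p,\quad\kappa_p=p^{-\lfloor k/2\rfloor},\qquad\omega_0=m^{-3}\prod_{p\notin\Sigma}|d_0|_p^{1/2}.
$$
We set $\kappa_v=1$ for $v\in S$. There are $\ll A^\ve Hg$ models for each $\fc$, and Lemma~\ref{l:vol} gives
\begin{equation}\label{eq:omega}
\omega\ll\omega_0/C,\qquad d\asymp d_0C^2.
\end{equation}

For each model let $\cZ$ be the set of pairs $(\nu,t)$, with $\nu\in E^*$ and $t$ an idele of $\fA$ such that $\nu\Nm t\in\cD$, modulo the relation $(\nu,t)\sim(\nu/\Nm z,zt)$ for $z\in\fA^*$. We give it the measure $\mu$ induced by counting measure on $E^*$ and by the Haar measures $\mu_v$ on $\fA_v^*$, where $\mu_p(\cO_p^*)=|d|_p^{1/2}$ and $\mu_\infty=du/|\Nm_{\fA/\QQ}u|$.

We say that a lattice $Y_p$ at a special prime is \emph{mixing} if it is stable under a subgroup of $\cO_p^*$ whose norms form a subgroup of bounded index in $\cO_{E,p}^*/(\ZZ_p+p\cO_{E,p})^*$. The lattice $\cO_p^\vee$ is mixing. So is any product of lattices in the factors $\fA_p'$ and $\fA''_p$ of Lemma~\ref{l:W}, as one sees on letting $\ZZ_p^*$ act on $\fA_p''$.

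\begin{lemma}\label{l:unfold}
Fix a profile and let $y>0$. For each model let $Y$ be an adelic body in $\fA$ with $\vol(Y)\ll ay$. Assume that $Y_p=\cO_p^\vee$ for $p\notin\Sigma$, that $\prod_{v\in\Sigma}\max\{1,\sup_{Y_v}\|u\|\}\leq A^{O(1)}$, and that at each special prime either $Y_p=R_p^\vee$ or $Y_p$ is mixing. Let $\cZ(Y)$ be the set of $(\nu,t)\in\cZ$ such that $tz\in Y$ for some $z\in\fA^*$. Then
$$
\sum_{\mathrm{models}}\mu(\cZ(Y))\ll A^\ve Hg\left(\frac{Cy}{b\sqrt D}+d_0^{-1/4}\sqrt{\frac{y\kappa}{b}}\right).
$$
The second term can be omitted if $D=1$ and $Y_p$ is mixing at every special prime.
\end{lemma}

\begin{proof}
Every point of $\cZ(Y)$ has a representative $(\nu,u)$ with $u\in Y$. Hence
\begin{equation}\label{eq:unfold}
\mu(\cZ(Y))\leq\sum_{\nu\in E^*}\prod_v\mu_v\{u\in Y_v:\nu\Nm u\in\cD_v\}.
\end{equation}
The condition on $u$ fixes $q_v=|\Nm_{\fA/\QQ}u|_v$ up to $\approx$, and $\prod_vq_v\asymp a$. Outside $\Sigma$ it also fixes the ideal $\fb=\Nm(u\mathfrak d)$ of $E$, where $\mathfrak d$ is the different of $\fA$. This ideal must be integral, and the places outside $\Sigma$ then contribute $\ll A^\ve\prod_{p\notin\Sigma}|d|_p^{1/2}$. For $v\in\Sigma$ put $x_v=\vol(Y_v)/(q_v|d|_v^{1/2})$, where $|d|_\infty$ is to be read as $1$. If $Q$ is the norm of $\fb$, then
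\begin{equation}\label{eq:xQ}
Q\prod_{v\in\Sigma}x_v\asymp d^{1/2}\vol(Y)/a\ll d^{1/2}y.
\end{equation}

Apart from factors whose product is $O(A^\ve)$, the contribution of $v\in\Sigma$ to \eqref{eq:unfold} is at most $|d|_v^{1/2}\min\{x_v,\kappa_v\}$. The first bound comes from the volume of $Y_v$. The second holds because, for $p\notin S$, the set $\cD_p$ is a coset of $(\ZZ_p+p^{\lfloor k/2\rfloor}\cO_{E,p})^*$, while $\Nm\cO_p^*$ has bounded index in $\cO_{E,p}^*$.

At a special prime we can usually replace $x_p$ by $x_p/p$. This is clear if $Y_p$ is mixing. If $Y_p=R_p^\vee$, it follows from Lemma~\ref{l:cover}, unless $q_p$ takes its largest value. In the latter case $p\sqrt{\delta_1\delta_2}\,u\in R_p^*$, so that $x_p=p^{-2}=\kappa_p/p$ and $\nu$ lies in a fixed coset of $(\ZZ_p+p\cO_{E,p})^*$. Let $b_1$ be the product of the primes where this happens. By \eqref{eq:xQ}, the term indexed by $\nu$ is
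\begin{equation}\label{eq:term}
\ll A^\ve\min\left\{\frac{b_1y}{bQ},\ d^{-1/4}\sqrt{\frac{y\kappa}{bQ}}\right\}.
\end{equation}

We now fix $b_1$ and the absolute values of $\nu,\nu'$ at the places in $\Sigma$, doing so dyadically at infinity. There are $O(A^\ve)$ choices, and each fixes $Q$ up to a bounded factor. We claim that the number of remaining pairs $(\nu,\fc)$ is
\begin{equation}\label{eq:pairs}
\ll A^\ve\left(\frac{QC}{b_1\sqrt D}+\sqrt{QC}\right).
\end{equation}
There are $O(1)$ choices of $\nu$ for each pair $(\fb,\fc)$. Consider the degree zero Arakelov class group of the order of conductor $b_1$ in $E$. It is an extension of the Picard group by a point, a circle or a line, and by genus theory it has $O(A^\ve)$ elements of order $2$. Outside $\Sigma$ the ideal of $\nu^{-1}$ is a fixed multiple of $\fb\fc^{-2}$. Thus the class of $\fb\fc^{-2}$ lies within $O(1)$ of a fixed class.

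Call an ideal primitive if no rational prime divides it. The primitive ideals of norm at most $x$ which are coprime to $b_1$, and whose class is within $O(1)$ of a given one, correspond to primitive vectors of a planar lattice in a box of relative area $O(x/(b_1\sqrt D))$. Their number is therefore $\ll1+x/(b_1\sqrt D)$. The ideal $\fc$ is primitive, and we write $\fb=j\fb_0$ with $j\in\mathbb{N}$ and $\fb_0$ primitive. For given $j$, we choose first whichever of $\fb_0$ and $\fc$ has the shorter range, and then count the other. This gives
$$
\ll A^\ve\left(\frac{QC}{j^2b_1\sqrt D}+\min\Bigl\{C,\frac Q{j^2}\Bigr\}\right)
$$
pairs, and \eqref{eq:pairs} follows on summing over $j$. The lemma is a consequence of \eqref{eq:omega}, \eqref{eq:term} and \eqref{eq:pairs}. For its last assertion, note that the first term of \eqref{eq:pairs} dominates when $b_1=D=1$.
\end{proof}

We shall sum over profiles by means of the following result. Call $p\notin S$ \emph{relevant} if $k>0$ or $p\mid d_0$.

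\begin{lemma}\label{l:sum}
Let $\sigma\geq0$. Suppose that each profile is given a weight $w=\prod w_v$, where the product is over $S$ and the relevant primes. Assume that $w_v\ll m_v^{2\sigma}$ for $v\in S$, and that
\begin{equation}\label{eq:crit}
w_p\ll p^{\sigma\max\{k,e\}-\max\{e,1\}}
\end{equation}
for relevant $p$. Then the sum of $Hw/n$ over the profiles with $M\leq Z$ is $O(A^\ve Z^{2\sigma})$.
\end{lemma}

\begin{proof}
We have $M_{3,p}^2=p^{\max\{k,e\}}$. Hence $w\ll A^\ve Z^{2\sigma}/(|\delta_1\delta_2|q)$, where $q$ is the product of the relevant primes with $e=0$. There are $O(A^\ve)$ profiles for given $\delta_1,\delta_2,q$ and given part of $n$ outside $S$. All of these are integers of size $A^{O(1)}$, and we conclude by \eqref{eq:DH}.
\end{proof}

\section{Counting: the upper bound}\label{s:upper}

In this section we prove Theorem~\ref{t:M}, whose second part is contained in Lemma~\ref{l:rho}.

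\subsection{A fixed profile}
Let $\Theta$ be the number of forms $F$ with a given profile.

\begin{lemma}\label{l:profile}
We have $\Theta\ll A^\ve Hg(T_1+\dots+T_5)$, where
\begin{gather*}
T_1=\frac{\rho_0a^2\omega_0}{b\sqrt D},\qquad T_2=\frac{\rho_0^{5/2}a}{d_0^{1/4}}\sqrt{\frac\kappa b},\qquad T_3=\frac{a^4\omega_0^3}{b\sqrt D},\\
T_4=\frac{A^{5/3}a^{5/2}\omega_0^{3/2}}{d_0^{1/4}}\sqrt{\frac\kappa b},\qquad T_5=\frac{A^{8/3}a^2\omega_0}{bm},
\end{gather*}
and $T_5$ is present only when $D=1$.
\end{lemma}

\begin{proof}
To each $F$ we attach the points $(\nu,t^Fu)\in\cZ$, for $u\in\prod_v\cV_v$. They form a set of measure $\gg A^{-\ve}\omega$. At each such point $(\nu,t)$ we have $\ell(B)\subset tR$, and $|\Tr_{E/\QQ}(\nu\Nm x)|_v\lesssim|F|_v$ for all $x\in t_vR_v$. Let $\rho$ be the number of elements of $\fA$ in $tR$. Since $F$ is determined by $\nu$ and the images under $\ell$ of the four unit vectors, a given point is attached to at most $\rho^4$ forms. Hence
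$$
\Theta\ll\frac{A^\ve}{\omega}\sum_{\mathrm{models}}\int\rho^4\,d\mu,
$$
the integral being over the points attached to some form.

The body $tR$ has volume $\asymp V$, where $V=a\omega$, so that $\rho\gg V$. Its dual is $t^{-1}R^\vee$, and we write $|\alpha|$ for the length of a vector in the dual lattice. Let $U\supseteq\ell(\QQ^4)$ be the span of the elements of $\fA$ in $tR$. Then $\rho\asymp\vol(tR\cap U)$. By \eqref{eq:dual}, the successive minima of the dual lattice in $U^\perp\subseteq W$ have product $\asymp V/\rho$.

We divide the integral according to $\dim U$, and dyadically according to $\rho$, the minima in $U^\perp$ and the norms of $t$ on the field factors of $\fA$. These numbers lie between $A^{-O(1)}$ and $A^{O(1)}$, by the product formula. If one of the resulting parts is contained in $\cZ(Y)$, with $Y$ as in Lemma~\ref{l:unfold}, then its contribution to $\Theta$ is $\ll A^\ve Hg$ times
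\begin{equation}\label{eq:master}
\frac{\rho^4}{\omega}\left(\frac{Cy}{b\sqrt D}+d_0^{-1/4}\sqrt{\frac{y\kappa}b}\right).
\end{equation}
We shall repeatedly use \eqref{eq:omega} and the bound $\rho_0\gg1$.

\medskip\noindent\emph{The case $\dim U=6$.} Here $\rho\asymp V$. Take $Y_p=\cO_p^\vee$ for all $p$. Let $Y_\infty$ be a product of balls, chosen so that $t^{-1}Y$ has large bounded volume in each field factor. Minkowski's theorem supplies the required $z\in\fA^*$, and $y\ll1$. Since $d_0\geq D^3$ and $\kappa\leq1/b$, we see that \eqref{eq:master} is $O(T_3)$.

\medskip\noindent\emph{The case $\dim U=4$.} Here $U=\ell(\QQ^4)$. Lemma~\ref{l:rho}, applied to $B'=\ell^{-1}(tR)$, gives $\rho\ll\rho_0$. Let $\alpha,\beta\in W$ realise the two minima, with $|\alpha|\leq|\beta|$. If $\alpha$ is invertible, we take $z=\alpha$ and let $Y$ be $R^\vee$, dilated by $O(|\alpha|)$ at infinity.

Otherwise write $\fA=\fA'\times\fA''$ as in Lemma~\ref{l:W}. Let $z$ have component $\alpha$ in $\fA'$ and the same component as $\beta$ in $\fA''$. It is invertible by Lemma~\ref{l:W}. We let $Y$ be the product of $R^\vee\cap\fA'$ and the projection of $R^\vee$ to $\fA''$, dilated by $O(|\alpha|)$ and $O(|\beta|)$ respectively.

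Since $\dim\fA'\geq3$, in both situations we can take $y\asymp(|\alpha||\beta|)^3/V\asymp V^2/\rho^3$. Thus \eqref{eq:master} is $O(T_1+T_2)$.

\medskip\noindent\emph{The case $\dim U=5$.} Now $U^\perp$ is spanned by a vector $\alpha$ of length $\asymp V/\rho$. Suppose first that $\alpha$ is invertible. As $R$ is a ring, $t\alpha R$ is contained in $R^\vee$, dilated by $O(|\alpha|)$ at infinity and by $O(1)$ at the other places of $S$. Comparing volumes, we get $a\omega\ll|\alpha|^6/\omega$. Therefore
$$
\rho\ll a^{5/6}\omega^{2/3}\ll A^{5/3},
$$
by \eqref{eq:a} and the bound $\omega\ll m^{-3}$. We take $z=\alpha$ and $y\asymp|\alpha|^6/V\asymp V^5/\rho^6$. The second term of \eqref{eq:master} is then $O(T_4)$. Since $\rho\gg V$, the first is $\ll CV^3/(\omega b\sqrt D)\ll\sqrt{T_1T_3}$.

Suppose finally that $\alpha$ is not invertible, so that $D=1$. Put $r=\dim\fA'\in\{3,4,5\}$ and $s=\vol(tR\cap\fA'')$. On $\fA'$ we take $Y$ to be $R^\vee\cap\fA'$, dilated by $O(|\alpha|)$. On $\fA''$ we choose $Y$ by Minkowski's theorem, as in the first case. By \eqref{eq:dual} we can take $y\asymp|\alpha|^rs/V$. The second term of \eqref{eq:master} can be omitted, and the first is
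\begin{equation}\label{eq:degenerate}
\ll\frac{CV^{r-1}\rho^{4-r}s}{\omega b}.
\end{equation}
We have $s\ll\rho$, so that \eqref{eq:degenerate} is $O(T_3)$ when $r=5$. We also have $s\ll Am\cdot m^{-(7-r)/2}$, by Lemma~\ref{l:vol}. When $r=4$ this shows that \eqref{eq:degenerate} is $O(\sqrt{T_3T_5})$.

When $r=3$ it gives $s\ll A/m$. The projection of $tR\cap U$ to $\fA'$ lies in the plane $\sum\alpha_\pi x_\pi=0$, and satisfies $|x_\pi|_v\lesssim|t_\pi|_v$. We bound its volume at each place using each of the three pairs of coordinates, and take the geometric mean. By the product formula its adelic volume is $\ll|t'|^{2/3}\ll(Am)^{2/3}$, where $t'$ is the component of $t$ in $\fA'$. Hence $\rho\ll s(Am)^{2/3}\ll A^{5/3}$, and \eqref{eq:degenerate} is $O(T_5)$.
\end{proof}

\subsection{The sum over profiles}
We restrict $M$ to a dyadic range and substitute \eqref{eq:a}. Then $gT_j\ll\Lambda_jw/n$, where $w$ is a product of local weights. These are bounded in Table~\ref{table}. In the column for primes with $k>0$ we have omitted the contribution $\lfloor k/6\rfloor$ of $g_p$. We have written $\iota=1$ if $p$ is special and $\iota=0$ otherwise, and $e^*=\min\{e,1\}$.

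\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$j$&$\Lambda_j$&$w_v$ for $v\in S$&$\log_pw_p$ for $k>0$&$w_p$ for $k=0$&$\sigma$\\ \hline
1&$A^4\rho_0$&$m_v^{4/3}$&$\lfloor k/2\rfloor-\iota$&$|d|_p^{1/2}$&$1$\\
2&$A^2\rho_0^{5/2}$&$m_v^{7/3}$&$3k/4-(e^*+\iota)/2$&$|d|_p^{1/4}$&$11/8$\\
3&$A^8$&$m_v^{-2/3}$&$-\lceil k/2\rceil-\iota$&$|d|_p^{3/2}$&$0$\\
4&$A^{20/3}$&$m_v^{5/6}$&$-(e^*+\iota)/2$&$|d|_p$&$1/2$\\
5&$A^{20/3}$&$m_v^{1/3}$&$-\iota$&$|d|_p^{1/2}$&$1/2$\\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Upper bounds for the local weights}\label{table}
\end{table}

In each row the hypotheses of Lemma~\ref{l:sum} hold with the stated value of $\sigma$. For $k>0$ one checks \eqref{eq:crit} directly, recalling that $k\equiv e\pmod2$ and that $e\neq1$ in the last row. It is enough to do so for $k\leq6$, since increasing $k$ by $6$ only improves the inequality. For $k=0$ one uses the table in \S\ref{s:prelim}. Primes of type $(3,3)$ are then not relevant, so that $v_p(d)=4$ if $e=0$, $v_p(d)\geq3$ if $e=1$, and $v_p(d)=2$ if $e=2$.

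It follows that the number of forms with $M$ in the given range is
$$
\ll A^\ve\bigl(A^4\rho_0M^2+A^2\rho_0^{5/2}M^{11/4}+A^8+A^{20/3}M\bigr).
$$
The first two terms both equal $A^{16/3}M^{3/2}$, which is $O(A^{20/3}M)$ by Lemma~\ref{l:rho}. Summing over dyadic ranges for $M$ and for the height completes the proof of Theorem~\ref{t:M}.

\section{Counting: the lower bound}\label{s:lower}

The field $K=\QQ(\theta)$ in \eqref{eq:SD} is cyclic of conductor $7$, with $\cO_K=\ZZ[\theta]$. The primes $2$ and $3$ are inert, and $\theta$ generates the prime above $7$. We consider the surfaces
\begin{equation}\label{eq:family}
L_1(x)L_2(x)L_3(x)=\Nm_{K/\QQ}L(x),
\end{equation}
where $L_1,L_2,L_3$ are linear forms over $\ZZ$ in four variables, and $L$ is one over $\cO_K$. This gives $24$ integer parameters. We take them in the dilate by $A^{1/3}$ of a small fixed box, on whose closure no conjugate of the first coefficient of $L$ vanishes. The surfaces then have height at most $A$. We impose the following conditions.
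\begin{itemize}
\item[(i)] For $p\in\{2,3,7\}$, the parameters lie in a small $p$-adic neighbourhood of those of \eqref{eq:SD}.
\item[(ii)] For every other $p$, no $L_i$ vanishes identically modulo $p$, and $L$ does not vanish identically modulo any prime above $p$. Moreover, for $i\neq j$, the map $(L,L_i,L_j):\FF_p^4\to\FF_p^5$ is injective.
\end{itemize}
Condition (ii) fails only on a closed subset of codimension at least $2$, and it holds for the parameters of \eqref{eq:SD}. By Ekedahl's sieve \cite{Ekedahl} there are therefore $\gg A^8$ parameter vectors satisfying (i) and (ii).

The surface \eqref{eq:SD} is smooth and everywhere locally soluble \cite{SD62}. Hence (i) ensures that \eqref{eq:family} is smooth, and that it has points over $\QQ_2,\QQ_3$ and $\QQ_7$. A smooth cubic surface has only $120$ Cayley--Salmon decompositions. Since our linear forms are primitive, the surface determines the $L_i$ up to $O(1)$ choices, and it determines $L$ up to $O(1)$ choices and a unit. There are only $O(1)$ possibilities for the unit, by the choice of box. We have thus obtained $\gg A^8$ distinct surfaces.

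\begin{lemma}
Each of these surfaces is counted by $\NBr(A)$.
\end{lemma}

\begin{proof}
There are clearly points at infinity and at the primes which split in $K$. Let $p\geq5$ be inert, and let $F$ be the reduction modulo $p$ of the difference of the two sides of \eqref{eq:family}. It has a non-trivial zero $x_0$, by the Chevalley--Warning theorem. Suppose that it has no non-singular zero. Then $F(x+sx_0)=F(x)+sQ(x)$ for a quadratic form $Q$, and we must have $Q=0$. If $L(x_0)=0$, it follows that $L_i(x_0)=0$ for all $i$, contrary to (ii). Hence $L(x_0)$ and the $L_i(x_0)$ are all non-zero. The characteristic polynomials of
$$
u=L(x)/L(x_0)\in\FF_{p^3}\quad\text{and}\quad w=\bigl(L_i(x)/L_i(x_0)\bigr)_i\in\FF_p^3
$$
then differ by a constant. By (ii), the non-degenerate senary form $\Tr u^2-\Tr w^2$ therefore vanishes on a subspace of dimension $4$, which is impossible. Thus the surface is everywhere locally soluble, by Hensel's lemma.

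The divisor of $L_1/L_2$ is a norm from $K$, and so the cyclic algebra $(K/\QQ,L_1/L_2)$ belongs to the Brauer group of the surface. By continuity it suffices to evaluate it at points with $L_1L_2L_3\neq0$. Its invariant vanishes at infinity and at split primes. Let $p$ be inert and let $x$ be a primitive $p$-adic solution. If $p$ divided two of the $L_i(x)$, it would divide $L(x)$. This is excluded by (ii) when $p\geq5$, and by inspection of \eqref{eq:SD} when $p\leq3$. The valuation of the right hand side of \eqref{eq:family} is divisible by $3$, and hence so is that of each $L_i(x)$. The invariant at $p$ therefore vanishes.

At $p=7$ we follow \cite{SD62}, using the coordinates of \eqref{eq:SD}. If $7$ divided both $t$ and $x$, then $7^3$ would divide the norm and $7$ would also divide $y$ and $z$. A primitive solution thus has $(t,x)\not\equiv(0,0)$ and $t(t+x)(2t+x)\equiv x^3\pmod7$. This forces $t\equiv5x\not\equiv0$, whence $L_1/L_2\equiv2\pmod7$. Since $2$ is not a cube modulo $7$, the invariant at $7$ is always non-zero. The Brauer--Manin set is therefore empty.
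\end{proof}

This shows that $\NBr(A)\gg A^8$. Together with Lemma~\ref{l:brauer} and Theorem~\ref{t:M}, it completes the proof of Theorem~\ref{t:main}.

\end{document}
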